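# Learning High-Dimensional Polytopes via Set Membership: A Quasi-polynomial Algorithm

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies the recovery of an unknown polytope in $\mathbb R^n$ from random points inside it. Polynomially many samples suffice, but fast algorithms have been known only for special shapes such as parallelepipeds and simplices. We give an algorithm that learns every polytope with $m$ facets, up to relative volume error $\varepsilon$, in time $\exp(\mathrm{polylog}(nm/\varepsilon))$. The guarantee also holds when the points follow an unknown log-concave density restricted to the polytope. Consequently, intersections of halfspaces are PAC learnable in quasi-polynomial time under every log-concave distribution. The algorithm is a set membership estimator guided by the samples near each facet. Whether polynomial time is possible remains open.

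## 1. Introduction

The problem of learning a polytope $P\subset\mathbb R^n$ from uniform samples goes back to Frieze, Jerrum and Kannan (1996), who solved it for parallelepipeds. That case later led to attacks on lattice signatures (Nguyen and Regev, 2009). Anderson, Goyal and Rademacher (2013) solved it for simplices. At the other extreme, arbitrary convex bodies require $2^{\Omega(\sqrt n)}$ samples (Goyal and Rademacher, 2009).

However, for polytopes with $m=\mathrm{poly}(n)$ facets, the obstacle is computational. The smallest such polytope containing the samples is accurate, but no fast way to find it is known. The algorithms for parallelepipeds and simplices rely on independent coordinates, which a general polytope lacks. Whether general polytopes can be learned efficiently has remained open since these works.

The same obstacle appears in learning an intersection of $m$ halfspaces from labeled examples. Under general log-concave distributions, the known running times are exponential in $m$ (Vempala, 2010a) or, under a margin condition, in roughly $\sqrt n$ (Patel and Vempala, 2026). Under the Gaussian distribution, time $n^{\mathrm{poly}(1/\varepsilon)\log m}$ suffices (Klivans, O'Donnell and Servedio, 2008), which is quasi-polynomial only for fairly large $\varepsilon$.

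We approach both problems through set membership estimation (SME), following the analysis of Li, Yu, Conger, Kargin and Wierman (2024) for linear control systems. SME keeps every parameter that violates no observation. Li et al. show that its accuracy is governed by the probability that the noise falls in a thin layer at the boundary of its support. If this probability is linear in the layer's width, wrong parameters are eliminated at a fast rate. A facet of $P$ is exactly such a boundary. The new difficulty is that we do not know which way it faces.

**Contributions.** To the best of our knowledge, this paper gives the first quasi-polynomial algorithm for learning general polytopes from interior points. It requires no margin, genericity or conditioning assumption.

Firstly, we allow the samples to follow any unknown log-concave density restricted to $P$ (Theorem 3.1). Secondly, for uniform samples we certify facets by counting boundary hits, and return a polytope with at most $m+2n$ facets (Theorem 3.3). Finally, we derive consequences for PAC learning and truncated distributions (Section 5).

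The main technical step is a procedure that approximates any given supporting halfspace of a log-concave distribution with inverse quasi-polynomial probability. Repeating it isolates a facet's boundary layer, and a linear program over the membership set then produces a safe cut.

Our result shows that the problem is not exponentially hard. It does not give polynomial time, which is the strongest form of the original question.

## 2. Problem Formulation and Preliminaries

### 2.1 Problem Formulation

**Assumption 2.1 (Log-concave samples in a polyhedron).** The set $P\subseteq\mathbb R^n$ is an intersection of at most $m$ halfspaces. The function $f:\mathbb R^n\to[0,\infty)$ is log-concave, and $0<\int_Pf<\infty$. The learner receives i.i.d. samples from the distribution $\nu$ with density proportional to $f\mathbf 1_P$. It knows $m$, but neither $P$ nor $f$.

Let $\mu$ be the measure with density $f/\int_Pf$. Thus $\mu(P)=1$, and $\nu$ is the restriction of $\mu$ to $P$. The total mass of $\mu$ may be infinite.

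**Definition 2.2 (Relative error).** The error of a set $Q$ is $\mu(P\triangle Q)$.

For $f\equiv1$, the error is $\mathrm{vol}(P\triangle Q)/\mathrm{vol}(P)$. Running time counts samples, random draws and arithmetic operations on real numbers. We treat symmetric eigendecomposition and linear programming as polynomial-time primitives.

### 2.2 Set Membership Estimation

For an affine function $\ell$, write $\sigma_\nu(\ell)$ for its standard deviation and $\|\ell\|_\nu$ for its $L^2(\nu)$ norm.

**Definition 2.3 (Slack function).** A slack function of $\nu$ is an affine function $\ell$ with $\ell\ge0$ almost surely and $\mathbb E_\nu\ell=1$.

After rescaling, $P=\{x:\ell_i(x)\ge0\text{ for all }i\}$, where the $\ell_i$ are slack functions. Given samples $x_1,\dots,x_N$, the membership set is

$$
\Theta_N=\Big\{\ell\text{ affine}:\ \ell(x_t)\ge0\text{ for all }t,\ \ \frac1N\sum_t\ell(x_t)=1\Big\}.
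$$

It contains a positive multiple of every $\ell_i$. Unlike the membership set of Li et al., it does not shrink to a point, so we must select among its elements. For a set $K$, which we call a *window*, let

$$
\ell_K\in\arg\min_{\ell\in\Theta_N}\ \frac1N\sum_{t:\,x_t\in K}\ell(x_t).\tag{1}
$$

This linear program pushes a data-consistent halfspace against the samples in $K$.

The counterpart of the tightness assumption of Li et al. is the following.

**Definition 2.4 (Exposed facet).** For parameters $s,\omega>0$, facet $i$ is exposed if $\nu(\ell_i\le s)\ge\omega$.

We take $\omega$ to be an inverse-polynomial multiple of $s$. We do not assume that facets are exposed. Instead, we prove that the others can be ignored.

## 3. Set Membership Learning Guarantees

### 3.1 Learning with an Unknown Log-concave Density

Fix $\varepsilon,\beta\in(0,1/2]$, and let $\Lambda=\log(2nm/(\varepsilon\beta))$. Set

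$$
\eta=\frac{\varepsilon}{10},\qquad R=\frac{20n}{\sqrt\eta},\qquad s=\Big(\frac{\varepsilon}{2nm}\Big)^{C_0},\qquad \omega=\frac{s\eta}{4mR},
$$

$$
\tau=\frac{32000s^2}{\omega},\qquad \Delta=\frac{1100nm\tau^2}{\omega}.
$$

Both $\tau$ and $\Delta$ are $s$ times a fixed polynomial in $n,m,\eta^{-1/2}$. We can therefore choose the universal constant $C_0$ so that

$$
s\le1/64,\qquad100m\tau\le\eta,\qquad48mR\Delta\le\eta.\tag{2}
$$

Finally, let $G=\lceil\exp(\Lambda^{C'})\rceil$, $\xi=\omega s^2/G$ and $N=\lceil(nG/(\xi\beta))^{C'}\rceil$, for a large universal constant $C'$.

**Algorithm 1.** Each step uses fresh samples.

1. Compute an empirical whitening map $\hat X$ (Lemma A.1), and let $B=\{x:\|\hat X(x)\|_\infty\le\sqrt{2n/\eta}\}$.
2. Run the procedure ZOOM of Lemma 4.4 independently $G$ times, obtaining windows $K^{(1)},\dots,K^{(G)}$.
3. Draw $N$ samples and solve (1) for each window.
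4. Return $Q=B\cap\bigcap_{r=1}^G\{\ell_{K^{(r)}}\ge0\}$.

**Theorem 3.1 (Quasi-polynomial learning).** *Under Assumption 2.1, Algorithm 1 uses at most $\exp(\Lambda^C)$ samples and operations, where $C$ is a universal constant. With probability at least $1-\beta$,*

$$
\mu(P\triangle Q)\le\varepsilon .
$$

Most windows in Step 2 are useless, and the algorithm does not need to recognize the useful ones. Every element of $\Theta_N$ removes almost none of $P$, so all $G$ cuts can be applied together. It is enough that each exposed facet has one good window.

**Corollary 3.2 (Uniform samples).** *Every polytope in $\mathbb R^n$ with $\mathrm{poly}(n)$ facets and nonempty interior can be learned from uniform samples, up to relative volume error $1/\mathrm{poly}(n)$, in time $n^{\mathrm{polylog}\,n}$.*

### 3.2 Removing Redundant Facets under Uniform Sampling

The output above may have quasi-polynomially many facets. When $f\equiv1$, we remove the redundant ones in two steps.

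**1) Count boundary hits.** Keep $\ell_K$ only if at least $\omega N/3$ samples satisfy $\ell_K(x_t)\le\tau$.

**2) Merge duplicates.** Among the functions kept, choose a maximal family whose pairwise distances in empirical $L^2$ norm exceed $4\Delta$. Let $Q'$ be the intersection of $B$ with the corresponding halfspaces.

**Theorem 3.3 (Few facets).** *Suppose $f\equiv1$. With probability at least $1-\beta$, the polytope $Q'$ has at most $m+2n$ facets and satisfies $\mathrm{vol}(P\triangle Q')\le\varepsilon\,\mathrm{vol}(P)$. Each selected function is within $\Delta$ of some $\ell_i$ in $L^2(\nu)$.*

**Remark 3.4 (Computational complexity).** The exponent $C$ is large and has not been optimized. The algorithm is not practical, and we report no experiments.

## 4. Proof Sketch of Theorem 3.1

The proof consists of five lemmas, whose complete proofs are in Appendix C. The first three describe procedures that receive samples but do not know the target function $\ell$. In these three lemmas, $\nu$ is any distribution with a log-concave density.

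**Definition 4.1 (Cost).** For $\Gamma\ge2$, a randomized procedure attains a goal *at cost $\Gamma$* if it uses at most $\exp(\Gamma^C)$ operations and attains the goal with probability at least $\exp(-\Gamma^C)$, for a universal constant $C$.

**Lemma 4.2 (WEAK: a correlated direction).** *Let $h\ge2$ and $\Gamma=h+\log(2n)$. Let $\ell$ be a nonconstant affine function with $\ell\ge0$ almost surely and $\mathbb E_\nu\ell\le h\sigma_\nu(\ell)$. At cost $\Gamma$, one can output an affine $Z$ with*

$$
\mathbb E_\nu Z^2\le2,\qquad\mathrm{Cov}_\nu(\ell,Z)\le-\rho\,\sigma_\nu(\ell).
$$

*Here $\rho=\Gamma^{-C_1}$, for a universal constant $C_1$.*

A variable that stops $h$ standard deviations from its mean has a large cumulant of order $O(h^2)$. On the other hand, the Poincaré inequality bounds all matricizations of the cumulant tensors. A random contraction can therefore make the hidden direction stand out.

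**Lemma 4.3 (NET: an approximate slack function).** *Let $\delta\in(0,1/2]$, and let $\ell$ be a slack function of $\nu$. At cost $1/\delta+\log(2n)$, one can output an affine $\hat\ell$ with $\|\hat\ell-\ell\|_\nu\le\delta$.*

We repeatedly reweight $\nu$ using Lemma 4.2. The mean of $\ell$ falls but cannot become negative, so its variance must eventually collapse. Only a few directions can collapse, and we guess within their span.

**Lemma 4.4 (ZOOM: a window for the boundary layer).** *Let $s,\omega\in(0,1/64]$, and let $\ell$ be a slack function with $\nu(\ell\le s)\ge\omega$. At cost $\log(n/(s\omega))$, one can output an intersection $K$ of at most $\lceil\log_2(1/s)\rceil$ halfspaces with*

$$
\nu(\{\ell\le s\}\setminus K)\le\omega/8,\qquad\mathbb E_\nu[\ell\mathbf 1_K]\le3000s^2 .
$$

Each round halves the thickness of the window while retaining the layer. The layer's mass keeps every window cheap to sample. Crucially, each round needs only inverse-logarithmic accuracy from Lemma 4.3.

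We now return to Algorithm 1.

**Lemma 4.5 (Safe and tight cuts).** *With probability at least $1-\beta$, the following hold.*

1. *$\nu(B^c)\le\eta$, and $|\ell_i|\le R$ on $B$ for all $i$.*
2. *Every $\ell\in\Theta_N$ satisfies $\nu(\ell<0)\le\xi$, and $\nu(\ell\le y)\le\xi+11y$ for $0\le y\le1/4$.*
3. *For every exposed $i$, one of the solutions of (1), denoted $\tilde\ell_i$, satisfies $\nu(\ell_i\le s,\ \tilde\ell_i\ge\tau)\le\omega/2$.*

**Lemma 4.6 (From boundary layers to volume).** *On the event of Lemma 4.5, for $0\le y\le\eta/(24m)$,*

$$
\mu\big(B\cap\{\tilde\ell_i\ge-y\text{ for all exposed }i\}\big)\le1+6\eta .
$$

**Proof of Theorem 3.1.** Lemma 4.5 gives $\mu(P\setminus Q)\le\eta+G\xi\le2\eta$. Lemma 4.6 with $y=0$ gives $\mu(Q)\le1+6\eta$. Hence

$$
\mu(P\triangle Q)=\mu(Q)-1+2\mu(P\setminus Q)\le10\eta=\varepsilon .
$$

Since $\log(n/(s\omega))=O(\Lambda)$, the $G$ runs of ZOOM and the $G$ linear programs take time $\exp(\Lambda^C)$. ∎

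## 5. Applications to Classification and Truncated Data

**Application to PAC learning.** Suppose examples are drawn from an unknown log-concave distribution $\mathcal D$ and labeled by membership in $P$.

**Corollary 5.1.** *Intersections of $m$ halfspaces can be learned under any $\mathcal D$ with a log-concave density, with error $\varepsilon$ and confidence $1-2\beta$, in time $\exp(\Lambda^C)$. Only the positive examples are used.*

*Proof.* Let $N_1$ be the sample budget of Algorithm 1, and draw $C(N_1+\log(1/\beta))/\varepsilon$ examples. If fewer than $N_1$ are positive, output the empty set. When $\mathcal D(P)\ge\varepsilon$, this happens with probability at most $\beta$. When $\mathcal D(P)<\varepsilon$, the empty set is accurate. Otherwise, run Algorithm 1 on the positive examples, which gives $\mathcal D(P\triangle Q)\le\varepsilon\mathcal D(P)$. ∎

**Application to truncated distributions.** In truncated statistics, samples are observed only if they fall in an unknown survival set.

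**Corollary 5.2.** *Let $\mathcal D$ have a log-concave density, and let $P$ be an intersection of $m$ halfspaces with $\mathcal D(P)>0$. From samples of $\mathcal D(\cdot\mid P)$, Algorithm 1 finds, with probability at least $1-\beta$, a set $Q$ such that $\mathcal D(\cdot\mid Q)$ is within $\varepsilon$ of $\mathcal D(\cdot\mid P)$ in total variation. The running time does not depend on $\mathcal D(P)$.*

*Proof.* The distance equals $1-\mu(P\cap Q)/\max\{1,\mu(Q)\}$, which is at most $\mu(P\triangle Q)$. ∎

## 6. Concluding Remarks

This paper shows that arbitrary polytopes can be learned from interior samples in quasi-polynomial time. The hard support constraint serves twice: it makes facet normals visible in low-order cumulants, and it makes every data-consistent cut safe.

We prove no computational lower bound, so polynomial time remains possible. Two other questions are whether polynomially many samples suffice at this running time, and whether the method can tolerate samples that fall outside $P$.

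## Roadmap for the appendices

- Appendix A collects notation and the published results that we use.
- Appendix B discusses related work and the origin of the techniques.
- Appendix C proves Lemmas 4.2–4.6.
- Appendix D proves Theorem 3.3.

## A. Additional notation and standard tools

The letters $C,c$ denote positive universal constants. Hats denote empirical quantities. A random vector is *isotropic* if it has mean zero and identity covariance.

For a symmetric tensor $T$, we write $T(v_1,\dots,v_r)$ for its contraction with $r$ vectors. A *matricization* of $T$ is the matrix obtained by splitting its indices into two nonempty groups. For matrices, $\|\cdot\|$ is the operator norm. The $j$th cumulant tensor of $X$ is $\kappa_j(X)$.

**(T1) Prékopa (1973).** Marginals of log-concave functions are log-concave.

**(T2) One-dimensional bounds** (Lovász and Vempala, 2007, Section 5). Let $Y$ have a log-concave density $\varphi$, mean $M$ and standard deviation $\sigma$. Then

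$$
\mathbb P(|Y-M|\ge r\sigma)\le e^{1-r},\qquad\min\{\mathbb P(Y\ge M),\mathbb P(Y\le M)\}\ge1/e,\qquad\varphi\le1/\sigma .
$$

Also $\sup\varphi\le e\varphi(M)$ (Fradelizi, 1997). Thus $\varphi\ge\varphi(y)/e$ between $y$ and $M$, which gives $\varphi(y)\le e/|y-M|$. We use two consequences:

$$
\mathbb P(Y<0)\le1/10\ \Longrightarrow\ \sigma\le4M,\tag{3}
$$

$$
M\ge1/2,\ \ 0\le y\le1/4\ \Longrightarrow\ \mathbb P(0\le Y\le y)\le11y.\tag{4}
$$

For (3), note that $1/e-1/10\le\mathbb P(0\le Y\le M)\le M/\sigma$.

**(T3) Klartag (2023).** Let $X$ be isotropic and log-concave in $\mathbb R^d$, with $d\le n$. Put $C_P=C\log(2n)\ge1$. Then $\mathrm{Var}\,\psi(X)\le C_P\,\mathbb E|\nabla\psi(X)|^2$ for smooth $\psi$, and the density of $X$ is at most $C_P^{d/2}$.

**(T4) Gaussian matrix series** (Tropp, 2015, Theorem 4.1.1). For $d_1\times d_2$ matrices $A_i$ and independent standard Gaussians $\zeta_i$,

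$$
\mathbb E\Big\|\sum_i\zeta_iA_i\Big\|^2\le C\log(d_1+d_2)\max\Big\{\Big\|\sum_iA_iA_i^\top\Big\|,\Big\|\sum_iA_i^\top A_i\Big\|\Big\}.
$$

**(T5) Hypercontractivity** (O'Donnell, 2014). A polynomial $z$ of degree at most $j$ in Gaussian variables satisfies $\mathbb Ez^4\le9^j(\mathbb Ez^2)^2$.

**(T6) Halfspaces** (Blumer et al., 1989; Vershynin, 2018). Given $N\ge2$ samples, each of the following holds with probability at least $1-\beta$.

- Every halfspace containing no sample has mass at most $C(n\log N+\log(1/\beta))/N$.
- For a fixed set $K$, all halfspaces $H$ satisfy $|\hat\nu(K\cap H)-\nu(K\cap H)|\le C\sqrt{(n+\log(1/\beta))/N}$.

**Lemma A.1 (Plug-in estimates).** *Let $\nu$ be log-concave, $k\ge2$ and $\xi\le1/10$. Draw at least $(nk)^{Ck}/(\xi^2\beta)$ samples. Let $\hat X$ whiten them, and let $\hat\kappa_j$ be the cumulants of the whitened sample. With probability at least $1-\beta$, there is an affine map $X$ that makes $\nu$ isotropic and satisfies*

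$$
\hat X=(I_n+E_0)X+e_0,\qquad\|E_0\|,\,|e_0|\le\xi,\qquad\|\hat\kappa_j-\kappa_j(X)\|_F\le\xi\quad(3\le j\le k).
$$

*Moreover, every affine $\psi$ satisfies $|\hat{\mathbb E}\psi-\mathbb E\psi|\le\xi\sigma_\nu(\psi)$. Its empirical variance and empirical $L^2$ norm are each within a factor $2$ of the true values.*

*Proof.* Work in isotropic coordinates. By (T2) and Hölder's inequality, each monomial of degree at most $k$ has second moment at most $(Ck)^{2k}$. By Chebyshev's inequality, all empirical moment tensors up to order $k$ have Frobenius error at most $\xi(nk)^{-C''k}$, for any desired constant $C''$, provided $C$ is large enough. This event is rotation invariant.

Any two whitenings of a sample differ by an orthogonal map. We may thus choose $X$ so that $\hat X=\hat\Sigma^{-1/2}(X-\hat{\mathbb E}X)$, where $\hat\Sigma$ is the empirical covariance of $X$. Near the true moments, the moment–cumulant formula and this whitening are $(nk)^{O(k)}$-Lipschitz. All claims follow. ∎

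**Time budgets.** We obtain samples from restricted or reweighted distributions by rejection, and abandon a run when it exceeds its budget. Suppose the acceptance probability is at least $p$. Then $2N_1/p$ trials yield $N_1$ samples with probability at least $1/2$. Their values are independent of the number of trials. Thus the budget costs at most a factor $2$ in success probability per call. An abandoned run of ZOOM returns $\mathbb R^n$.

## B. More discussion of related work

**Halfspaces and truncation.** Under log-concave distributions, polynomial time is known for two origin-centered halfspaces (Klivans, Long and Tang, 2009). Kane, Klivans and Meka (2013) handle a constant number of halfspaces at constant accuracy, also with label noise. For Gaussians, Vempala (2010b) obtains time polynomial in $n$ but exponential in $m$. Kontonis, Tzamos and Zampetakis (2019) and Lee, Mehrotra and Zampetakis (2024) study unknown truncation sets. For general polyhedra, their exponents depend polynomially on $1/\varepsilon$.

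**Set membership.** Combining feasibility with boundary mass is the idea we take from Li et al. (2024). Zeng, Yu and Ozay (2025) show that the resulting identification rate is optimal, and Xu and Li (2026) apply SME to bandits. Our samples are independent, so we do not need the stopping-time construction of Li et al.

**Other ingredients.** Several steps adapt known techniques.

- Iterating the Poincaré inequality on polynomials appears in Kothari and Steinhardt (2017) and Liu and Li (2022).
- Amplifying a tensor component by random contractions appears in Barak, Kelner and Steurer (2015) and Ma, Shi and Steurer (2016).
- Iterating (T4) goes back to Haagerup and Pisier (1993).
- Vempala (2010b) finds normals as directions of reduced variance.
- ZOOM resembles the localization of Awasthi, Balcan and Long (2017).
- Program (1) resembles the anchored relaxation of Bahmani and Romberg (2017).

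## C. Proof of Theorem 3.1

### C.1 Proof of Lemma 4.2

The proof has four steps: (i) find a large cumulant, (ii) bound all matricizations, (iii) extract a direction, and (iv) account for sampling error.

#### Step (i): A one-sided bound forces a large cumulant

**Lemma C.1.** *Let $Y$ have all moments, mean $0$ and variance $1$, with $Y\le h$ and $h\ge2$. Put $d=\lceil4h^2\rceil$, $k=2d+1$ and $\vartheta=1/(14\sqrt k)$. Then $|\kappa_j(Y)|\ge\vartheta^j$ for some $3\le j\le k$.*

*Proof.* Suppose not. Let $\mathrm{He}_i$ be the Hermite polynomials. Their generating function shows that $\mathbb E\,\mathrm{He}_i(Y)$ is a sum of products of cumulants, over partitions of $\{1,\dots,i\}$ into blocks of size at least $3$. It therefore vanishes for $i=1,2$, and its absolute value is at most $(i\vartheta)^i$ for $3\le i\le k$.

Let $\zeta$ be standard Gaussian, and take norms in its $L^2$ space. Define

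$$
\phi=\frac1{\sqrt2}\Big(\frac{\mathrm{He}_d}{\sqrt{d!}}+\frac{\mathrm{He}_{d-1}}{\sqrt{(d-1)!}}\Big),\qquad p(y)=(h-y)\phi(y)^2 .
$$

We have $\|\phi\|=1$. The three-term recurrence gives

$$
\mathbb Ep(\zeta)=h-\sqrt d\le-\sqrt d/2,\qquad\|(h-y)\phi\|\le h+\sqrt d+\sqrt{d+1}\le3\sqrt d .
$$

On polynomials of degree at most $k$, differentiation has norm at most $\sqrt k$. The Leibniz rule and Cauchy–Schwarz therefore give $|\mathbb Ep^{(i)}(\zeta)|\le3\sqrt d\,(2\sqrt k)^i$.

Now expand $p=\sum_{i\le k}\mathbb Ep^{(i)}(\zeta)\,\mathrm{He}_i/i!$. Since $i^i/i!\le e^i$,

$$
\mathbb Ep(Y)\le-\frac{\sqrt d}2+3\sqrt d\sum_{i\ge3}(2e\sqrt k\,\vartheta)^i\le-\frac{\sqrt d}2+0.3\sqrt d<0 .
$$

This contradicts $p(Y)\ge0$. ∎

#### Step (ii): Cumulant tensors have bounded matricizations

**Lemma C.2.** *If $X$ is isotropic and log-concave in $\mathbb R^n$, every matricization of $\kappa_j(X)$ has norm at most $(2j\sqrt{C_P})^j$.*

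*Proof.* Let $\chi(\theta)=\log\mathbb Ee^{\langle\theta,X\rangle}$, which is analytic near $0$. Define symmetric tensor-valued polynomials $\Psi_\alpha$ by

$$
e^{\langle\theta,x\rangle-\chi(\theta)}=\sum_{\alpha\ge0}\langle\Psi_\alpha(x),\theta^{\otimes\alpha}\rangle .
$$

Then $\Psi_0=1$, and $\mathbb E\Psi_\alpha(X)=0$ for $\alpha\ge1$. For a symmetric tensor $S$, differentiation gives $\partial_i\langle\Psi_\alpha,S\rangle=\langle\Psi_{\alpha-1},S(e_i)\rangle$. Applying (T3) $\alpha$ times yields

$$
\mathbb E\langle\Psi_\alpha(X),S\rangle^2\le C_P^\alpha\|S\|_F^2 .
$$

Hence $U_{\alpha,\alpha'}=\mathbb E[\Psi_\alpha\otimes\Psi_{\alpha'}]$, viewed as an $n^\alpha\times n^{\alpha'}$ matrix, has norm at most $C_P^{(\alpha+\alpha')/2}$.

Multiplying two generating functions and taking expectations gives

$$
\chi(\theta+\theta')-\chi(\theta)-\chi(\theta')=\log\Big(1+\sum_{\alpha,\alpha'\ge1}\langle U_{\alpha,\alpha'},\theta^{\otimes\alpha}\otimes\theta'^{\otimes\alpha'}\rangle\Big).
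$$

Compare the terms of bidegree $(\alpha,\alpha')$, where $\alpha+\alpha'=j$. On the left we obtain $\kappa_j/(\alpha!\,\alpha'!)$. On the right we obtain one term for each pair of compositions of $\alpha$ and $\alpha'$ with the same number of parts. There are at most $2^j$ such pairs.

Each term is a Kronecker product of matrices $U$, symmetrized on both sides, with a coefficient of absolute value at most $1$. Symmetrization is an orthogonal projection, so each term has norm at most $C_P^{j/2}$. Finally, $\alpha!\,\alpha'!\le j^j$. ∎

#### Step (iii): Random contractions reveal a direction

**Lemma C.3.** *Let $T$ be a symmetric tensor of order $j\ge3$ whose matricizations have norm at most $b^j$, where $b\ge2$. Let $u$ be a unit vector with $|\langle T,u^{\otimes j}\rangle|\ge1$. Put*

$$
b_1=b\sqrt{Cj\log(2n)},\qquad A=(10b_1)^3 .
$$

*Let $g_1,\dots,g_{j-2}$ be independent standard Gaussian vectors. With probability at least $81^{-j}e^{-j^3A^2}/16$, every orthonormal eigenbasis of the matrix $T(g_1,\dots,g_{j-2})$ contains a vector $v$ with $|\langle v,u\rangle|\ge1/(51A^3)$.*

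*Proof.* **The unshifted matrix.** Let $W_0=T(g_1,\dots,g_{j-2})$. Condition on $g_1,\dots,g_{r-1}$. Any matricization of $T(g_1,\dots,g_r)$ is then a Gaussian series in $g_r$. Its two variance terms in (T4) are squared norms of matricizations of $T(g_1,\dots,g_{r-1})$.

Bound their maximum by their sum. Each contraction then multiplies the largest expected squared matricization norm by at most $Cj\log(2n)$. Therefore $\mathbb E\|W_0\|^2\le b_1^{2j}$.

**Choice of shift.** For $1\le i\le j$, let $\phi_i$ be the Frobenius norm of $T$ contracted with $i$ copies of $u$. Then

$$
b^j\ge\phi_1\ge\dots\ge\phi_j\ge1 .
$$

Let $\Phi=\max_iA^i\phi_i\ge A^j$. Since $A^{j-2}\ge(10b_1)^j>b^j$, the maximum is attained at an index $r+2$ with $1\le r\le j-2$. Define

$$
W=T(jAu+g_1,\dots,jAu+g_r,\ g_{r+1},\dots,g_{j-2}),
$$

$$
W_1=W-W_0,\qquad z=u^\top Wu,\qquad z_0=(jA)^r\phi_{r+2}=j^r\Phi/A^2 .
$$

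In particular, $z_0\ge A^{j-2}\ge(10b_1)^j$.

**Second moments.** Expand $W$ over the subsets $S\subseteq\{1,\dots,r\}$ of positions that receive $jAu$. Different subsets give orthogonal terms. Contraction with an independent standard Gaussian vector preserves expected squared Frobenius norm. Hence $\mathbb Ez^2\ge z_0^2$, and

$$
\mathbb E\|W_1\|_F^2=\sum_{S\ne\emptyset}(jA)^{2|S|}\phi_{|S|}^2\le\Phi^2(1+j^2)^r\le2A^4z_0^2 .
$$

Also $\mathbb E\|W_0\|^2\le10^{-6}z_0^2$. Thus

$$
Y=z^2-16\|W_0\|^2-\frac{\|W_1\|_F^2}{16A^4}
$$

satisfies $\mathbb EY\ge\mathbb Ez^2/2$. Since $Y\le z^2$, Cauchy–Schwarz and (T5) give $\mathbb P(Y>0)\ge9^{-j}/4$.

**An eigenvector.** On $\{Y>0\}$, we have $z\ne0$, $\|W_0\|\le|z|/4$ and $\|W_1\|_F\le4A^2|z|$. By Weyl's inequality, at most $256A^4$ eigenvalues of $W$ exceed $|z|/2$ in absolute value. None exceeds $5A^2|z|$. Expanding $u$ in an eigenbasis gives

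$$
|z|\le|z|/2+1280A^6|z|\max_v\langle v,u\rangle^2 .
$$

Hence some eigenvector satisfies $|\langle v,u\rangle|\ge1/(51A^3)$.

**Removing the shift.** The likelihood ratio of the shifted Gaussians with respect to the unshifted ones has second moment $e^{rj^2A^2}\le e^{j^3A^2}$. By Cauchy–Schwarz, an event of shifted probability $p$ has unshifted probability at least $p^2e^{-j^3A^2}$. ∎

#### Step (iv): The procedure

Take $k,\vartheta$ from Lemma C.1, and put $b=4k\sqrt{C_P}/\vartheta$. Let $A$ be the value in Lemma C.3 for $j=k$. All of $k,b,A$ are polynomial in $\Gamma$. Choose $C_1$ so that $2\rho\le1/(51A^3)$.

WEAK applies Lemma A.1 with accuracy $\min\{\vartheta^k/2,\rho\}$ and failure probability $1/2$. It picks $j\in\{3,\dots,k\}$ uniformly and forms $\hat\kappa_j(g_1,\dots,g_{j-2})$. It then picks a uniform vector $v$ from an eigenbasis, gives it a random sign, and returns $Z=\langle v,\hat X\rangle$.

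On the event of Lemma A.1, write $\ell=\mathbb E\ell-\sigma_\nu(\ell)\langle u,X\rangle$ with $|u|=1$. Then $\langle u,X\rangle\le h$. By Lemmas C.1 and C.2, for some $j$ the tensor $2\vartheta^{-j}\hat\kappa_j$ satisfies the hypotheses of Lemma C.3.

Thus $\langle v,u\rangle\ge2\rho$ with probability at least $\exp(-\Gamma^C)$. In that case,

$$
\mathrm{Cov}(\ell,Z)=-\sigma_\nu(\ell)\langle v,(I_n+E_0)u\rangle\le-\rho\,\sigma_\nu(\ell),
$$

and $\mathbb EZ^2\le2$. The running time is $(nk)^{O(k)}\rho^{-2}\le\exp(\Gamma^C)$. ∎

### C.2 Proof of Lemma 4.3

Put $\lambda_0=1/(256\pi eC_P)$, $\delta'=\delta\sqrt{\lambda_0}/8$ and $h=1/\delta'$. Let $\rho$ be as in Lemma 4.2 for this $h$.

By (T2), there is a universal $C_2\ge8$ such that $(\mathbb EZ^4)^{1/2}\le C_2$ for every log-concave $Z$ with $\mathbb EZ^2\le2$. Set $\gamma=\rho/C_2$ and $J_1=\lceil2/(\gamma\rho\delta')\rceil$.

#### Step (i): Reweight until the variance collapsesStart from $\nu_0=\nu$. At stage $i<J_1$, toss a fair coin to decide whether to stop. If the procedure continues, it calls WEAK on $\nu_i$ and sets

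$$
w=\min\{1,(\tfrac12+\gamma Z)_+\},\qquad d\nu_{i+1}\propto w\,d\nu_i .
$$

The weight is log-concave, so $\nu_{i+1}$ is log-concave.

Consider a run that continues exactly as long as $\sigma_i:=\sigma_{\nu_i}(\ell)>\delta'$, and in which every call succeeds. We show inductively that $\mathbb E_{\nu_i}\ell\le1$, so Lemma 4.2 applies at each stage.

We have $1/4\le\mathbb E_{\nu_i}w\le1$ and $|w-\frac12-\gamma Z|\le\gamma^2Z^2/2$. Therefore

$$
\mathrm{Cov}_{\nu_i}(\ell,w)\le-\gamma\rho\sigma_i+\gamma^2C_2\sigma_i/2=-\gamma\rho\sigma_i/2 .
$$

It follows that

$$
\mathbb E_{\nu_{i+1}}\ell=\mathbb E_{\nu_i}\ell+\frac{\mathrm{Cov}_{\nu_i}(\ell,w)}{\mathbb E_{\nu_i}w}\le\mathbb E_{\nu_i}\ell-\frac{\gamma\rho\delta'}2 .
$$

The mean stays positive, so the run stops before stage $J_1$. Its final distribution $\nu'$ satisfies

$$
\sigma_{\nu'}(\ell)\le\delta',\qquad d\nu'/d\nu\le4^{J_1}.\tag{5}
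$$

Every $\nu_i$ along this run can be sampled with acceptance probability at least $4^{-J_1}$.

#### Step (ii): Guess within the collapsed directions

Let $\bar x,\Sigma$ be the mean and covariance of $\nu$, and let $\Sigma'$ be the covariance of $\nu'$. Write $|a|_\Sigma^2=a^\top\Sigma a$. By Lemma A.1, with constant probability we obtain estimates $\hat\Sigma,\hat\Sigma'$ that are accurate within a factor $2$. We also obtain $\hat x$ with $|\langle a,\hat x-\bar x\rangle|\le\delta|a|_\Sigma/20$ for all $a$.

Diagonalize $\hat\Sigma'$ relative to $\hat\Sigma$. Let $V$ be the span of the eigenvectors with eigenvalue at most $\lambda_0$. NET draws $v$ uniformly from $\{v\in V:|v|_{\hat\Sigma}\le7\}$ and returns

$$
\hat\ell(x)=1-\langle v,x-\hat x\rangle .
$$

**The subspace is small.** Let $d=\dim V\ge1$; the case $V=\{0\}$ needs no bound. On $V$, we have $\Sigma'\preceq4\lambda_0\Sigma$. A $\Sigma$-orthonormal basis of $V$ defines a $d$-dimensional marginal that is isotropic under $\nu$. Under $\nu'$, Markov's inequality places this marginal in a fixed ball of radius $\sqrt{8\lambda_0d}$ with probability at least $1/2$.

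This ball has volume at most $(16\pi e\lambda_0)^{d/2}$. By (5) and (T3),

$$
\tfrac12\le4^{J_1}(16\pi e\lambda_0C_P)^{d/2}=4^{J_1-d}.
$$

Hence $d\le J_1$.

**The subspace nearly contains the target.** Write $\ell=1-\langle a,x-\bar x\rangle$. By (3), $|a|_\Sigma\le4$. Decompose $a=a_V+a_\perp$ in the eigenbasis. Then

$$
\lambda_0|a_\perp|_{\hat\Sigma}^2\le|a|_{\hat\Sigma'}^2\le2\delta'^2 .
$$

Thus $|a_\perp|_\Sigma\le\delta/4$. Also $|a_V|_{\hat\Sigma}\le6$.

With probability at least $(\delta/56)^{J_1}$, we have $|v-a_V|_{\hat\Sigma}\le\delta/8$. Since $|v|_\Sigma\le10$, this gives

$$
\|\hat\ell-\ell\|_\nu\le\frac\delta4+\frac{\sqrt2\,\delta}8+\frac\delta2\le\delta .
$$

Both $h$ and $J_1$ are polynomial in $1/\delta+\log(2n)$. Multiplying the conditional success probabilities of the coins, the calls and the final guess gives the claimed cost. ∎

### C.3 Proof of Lemma 4.4

Let $L=\{\ell\le s\}$ and $J=\lceil\log_2(1/s)\rceil$. Set

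$$
\delta=\frac1{8(2+\log(8J/\omega))}.
$$

Start from $K_0=\mathbb R^n$, and let $\nu_t=\nu(\cdot\mid K_t)$. At round $t<J$, toss a fair coin to decide whether to stop. If the procedure continues, it calls NET on $\nu_t$ with accuracy $\delta$ and sets

$$
K_{t+1}=K_t\cap\{\hat\ell\le1/4\}.
$$

ZOOM returns the last window.

Put $M_t=\mathbb E_{\nu_t}\ell$, so that $\ell/M_t$ is a slack function of $\nu_t$. Consider a run that continues exactly as long as $M_t>8s$, and in which every call satisfies $\|\hat\ell-\ell/M_t\|_{\nu_t}\le\delta$. We prove by induction that

$$
\nu(L\setminus K_t)\le\frac{t\omega}{8J},\qquad M_t\le2^{-t}.\tag{6}
$$

Let $S_t=K_t\cap\{|\hat\ell-\ell/M_t|>1/8\}$. By (T2) and the choice of $\delta$,

$$
\nu(S_t)\le\nu_t(S_t)\le\omega/(8J).
$$

On $(L\cap K_t)\setminus S_t$, we have $\hat\ell\le s/M_t+1/8\le1/4$. This proves the first part of (6) for $t+1$. In particular, $\nu(K_{t+1})\ge7\omega/8$, so $\nu_{t+1}(S_t)\le1/7$.

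On $K_{t+1}\setminus S_t$, we have $\ell\le3M_t/8$. But (T2) gives $\nu_{t+1}(\ell\ge M_{t+1})\ge1/e>1/7$. Therefore $M_{t+1}\le3M_t/8$, which completes the induction.

The run ends by round $J$, with a window $K$ such that $\nu(L\setminus K)\le\omega/8$ and $\mathbb E[\ell\mid K]\le8s$. Markov's inequality and (4) give

$$
\nu(K)\le2\nu(\ell\le16s)\le352s .
$$

Hence $\mathbb E[\ell\mathbf 1_K]\le3000s^2$.

Every window along this run has mass at least $7\omega/8$. Both $J$ and $1/\delta$ are $O(\log(1/(s\omega)))$. The cost follows from Lemma 4.3. ∎

### C.4 Proof of Lemma 4.5

**The box.** Apply Lemma A.1 with accuracy $1/10$ and failure probability $\beta/4$. Each coordinate of $\hat X$ has second moment at most $2$, so $\nu(B^c)\le\eta$. On $B$, we have $|X|\le3n/\sqrt\eta$. Thus every affine $\psi$ satisfies

$$
\sup_B|\psi|\le(R/5)\|\psi\|_\nu .\tag{7}
$$

By (3), $\|\ell_i\|_\nu\le\sqrt{17}<5$. This proves part 1.

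**The windows.** By Lemma 4.4 and the choice of $G$, with probability at least $1-\beta/4$ every exposed facet $i$ has a successful window $K_i$. Condition on all the windows.

**The fresh sample.** By (T6), Lemma A.1 and Chebyshev's inequality, the following hold together with probability at least $1-\beta/2$.

- (a) Every $\ell\in\Theta_N$ satisfies $\nu(\ell<0)\le\xi$.
- (b) If $K$ is a window or $\mathbb R^n$, then $|\hat\nu(K\cap H)-\nu(K\cap H)|\le\xi$ for every halfspace $H$.
- (c) Every affine $\psi$ satisfies $|\hat{\mathbb E}\psi-\mathbb E\psi|\le\xi\sigma_\nu(\psi)$, and its empirical $L^2$ norm is within a factor $2$ of $\|\psi\|_\nu$.
- (d) For every exposed $i$, $\hat{\mathbb E}[\ell_i\mathbf 1_{K_i}]\le4000s^2$.

Let $\ell\in\Theta_N$ have mean $M$. By (a) and (3), $\sigma_\nu(\ell)\le4M$. By (c), $|M-1|\le4\xi M$. Therefore

$$
1/2\le M\le2,\qquad|M-1|\le8\xi .\tag{8}
$$

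Part 2 now follows from (a) and (4). It is immediate for the constant function $1$.

For part 3, let $\tilde\ell_i=\ell_{K_i}$. By (c), $\hat{\mathbb E}\ell_i\ge1/2$. The function $\ell_i/\hat{\mathbb E}\ell_i$ is feasible for (1), so (d) gives

$$
\hat{\mathbb E}[\tilde\ell_i\mathbf 1_{K_i}]\le8000s^2 .
$$

Since $\tilde\ell_i$ is nonnegative on the sample, Markov's inequality yields

$$
\hat\nu(K_i\cap\{\tilde\ell_i\ge\tau\})\le8000s^2/\tau=\omega/4 .
$$

Using (b) and Lemma 4.4, we conclude that

$$
\nu(\ell_i\le s,\ \tilde\ell_i\ge\tau)\le\omega/4+\xi+\omega/8\le\omega/2 .\qquad∎
$$

### C.5 Proof of Lemma 4.6

Define

$$
F(t,r)=\mu\big(B\cap\{\ell_i\ge-t\text{ for all }i\}\cap\{\tilde\ell_i\ge r\text{ for all exposed }i\}\big).
$$

This is finite because $B$ is bounded. It is jointly log-concave in $(t,r)$ by (T1). Since $|\ell_i|\le R$ on $B$, the quantity to be bounded is $F(R,-y)$.

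Lemma 4.5, (2) and $\xi\le\tau$ give

$$
F(0,2\tau+y)\ge1-\eta-12m(2\tau+y)\ge1-2\eta .\tag{9}
$$

In particular, $1/2\le F(0,\tau)\le1$.

Next, we have

$$
F(0,\tau)-F(-s,\tau)\le m\omega .
$$

Indeed, a point counted in this difference lies in the layer $\{0\le\ell_i<s\}$ of some facet. An unexposed facet contributes less than $\omega$ by definition. An exposed facet contributes at most $\omega/2$ by Lemma 4.5.

It follows that $\log F(0,\tau)-\log F(-s,\tau)\le4m\omega$. Concavity in $t$ extends this slope bound outside $P$:

$$
\log F(R,\tau)\le\log F(0,\tau)+\frac Rs\,4m\omega\le\eta .
$$

Finally, $\tau$ is the midpoint of $-y$ and $2\tau+y$. Log-concavity in $r$, monotonicity in $t$ and (9) give

$$
F(R,-y)\le\frac{F(R,\tau)^2}{F(R,2\tau+y)}\le\frac{e^{2\eta}}{1-2\eta}\le1+6\eta .\qquad∎
$$

## D. Proof of Theorem 3.3

Work on the event of Appendix C.4. Place the origin at the centroid of $P$, so that $\ell_i=1-\langle a_i,x\rangle$. For $\ell\in\Theta_N$ with mean $M$, write $\ell/M=1-\langle a,x\rangle$ and define

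$$
S_i(\ell)=\{x\in P:\ 0\le\ell(x)\le\tau,\ \ \ell_i(x)\le8\tau\}.
$$

**Lemma D.1 (Shared boundary hits identify a facet).** *If $\nu(S_i(\ell))\ge\omega/(4m)$, then $\|\ell-\ell_i\|_\nu\le\Delta$.*

*Proof.* By (8), both $\langle a,x\rangle$ and $\langle a_i,x\rangle$ lie in $[1-8\tau,1]$ on $S_i(\ell)$. Thus $S_i(\ell)$ is contained in

$$
D=\{x\in P:\ |\langle a-a_i,x\rangle|\le16\tau\langle a_i,x\rangle\},
$$

which is the intersection of $P$ with a cone. It also avoids the interior of $(1-8\tau)P$. By scaling,

$$
\nu(S_i(\ell))\le\big(1-(1-8\tau)^n\big)\nu(D)\le8n\tau\,\nu(D).
$$

Let $\sigma=\|\langle a-a_i,\cdot\rangle\|_\nu$. On $D$, we have $|\langle a-a_i,x\rangle|\le16\tau$. If $\sigma>0$, the density bound in (T2) gives $\nu(D)\le32\tau/\sigma$. Hence

$$
\sigma\le1024nm\tau^2/\omega .
$$

Finally, (3) and (8) give $\|\ell-\ell/M\|_\nu\le40\xi$. The two bounds sum to at most $\Delta$. ∎

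**Every exposed facet is retained.** For exposed $i$, Lemma 4.5 gives $\nu(\ell_i\le s,\ \tilde\ell_i<\tau)\ge\omega/2$. By (b), $\tilde\ell_i$ has at least $\omega N/3$ boundary hits and is kept.

**Every retained function is near a facet.** Suppose $\ell$ is kept. By (a) and (b),

$$
\nu(0\le\ell\le\tau)\ge\omega/3-2\xi .
$$

Consider a point $x$ in this layer with $\ell_i(x)>8\tau$ for all $i$. Its dilation $(1+8\tau)x$ lies in $P$. It also violates $\ell$, because

$$
\langle a,(1+8\tau)x\rangle\ge(1+8\tau)(1-2\tau)>1 .
$$

Dilation increases volume, so these points have mass at most $\nu(\ell<0)\le\xi$. The remaining points have mass at least $\omega/4$ and belong to $\bigcup_iS_i(\ell)$. Lemma D.1 therefore applies for some $i$.

**Counting facets and bounding the error.** Two retained functions within $\Delta$ of the same $\ell_i$ have empirical distance at most $4\Delta$, by (c). Hence at most $m$ functions are selected, and $Q'$ has at most $m+2n$ facets.

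By maximality, each $\tilde\ell_i$ is within $8\Delta$ of a selected function in $L^2(\nu)$. By (7), they differ by at most $y=2R\Delta$ on $B$. Consequently,

$$
Q\subseteq Q'\subseteq B\cap\{\tilde\ell_i\ge-y\text{ for all exposed }i\}.
$$

Condition (2) gives $y\le\eta/(24m)$, so Lemma 4.6 yields $\mu(Q')\le1+6\eta$. Also $\mu(P\setminus Q')\le\mu(P\setminus Q)\le2\eta$. Therefore $\mu(P\triangle Q')\le10\eta=\varepsilon$. ∎
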